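\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem*{Theorem*}{Theorem}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Hr}{\mathcal{H}_r(n,p)}
\newcommand{\Hp}{\mathcal{H}_r(n,p,\kappa)}
\newcommand{\Hh}{\widehat{H}}

\title{The Small-Depth Circuit Complexity of Finding Large Cliques\\ in Dense Random Graphs and Hypergraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Karp's conjecture asserts that no efficient algorithm finds a clique of size $(1+\eps)\log_2 n$ in $G(n,1/2)$. We prove it for unbounded fan-in Boolean circuits of depth $o(\log n/\log\log n)$ and determine the exact exponent. For $0<\eps<1$, such circuits need size $n^{(\eps^2/2-o(1))\log_2 n}$, and constant-depth circuits come arbitrarily close to this exponent. In contrast, polynomial size and depth $O(\sqrt{\log n})$ suffice to find a clique of size $(1-\eps)\log_2 n$. The range of depths cannot be extended to all of $O(\log n/\log\log n)$ without proving a superpolynomial formula lower bound.

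We also prove the planted clique conjecture for the same circuits. Detecting a planted clique of size $n^{1-\gamma}$ in $G(n,1/2)$ requires size $n^{(\gamma^2/2-o(1))\log_2 n}$, and this exponent is again optimal. Both results hold for every fixed edge probability and for $r$-uniform hypergraphs.

The proof resembles the resampling and forbidden-structure method that Dhawan and Wang used for low-degree polynomials on sparse hypergraphs. We resample vertices instead of edges and, following Rossman, move along the gates of the circuit instead of along a path of inputs.
\end{abstract}

\tableofcontents

\section{Introduction}

A \emph{clique} in an $r$-uniform hypergraph is a set of vertices all of whose $r$-subsets are edges. In the random hypergraph $\Hr$, each $r$-subset of $[n]$ is an edge independently with probability $p$. For $r=2$ we write $G(n,p)$. Complementation exchanges cliques and independent sets, so all results below apply to independent sets as well. Logarithms are in base $2$ unless a base is shown.

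\subsubsection*{Finding Cliques in Random Graphs}

With high probability the largest clique of $G(n,1/2)$ has size $(2+o(1))\log n$, while the greedy algorithm stops at $(1+o(1))\log n$ \cite{GM75,Mat76}. In 1976 Karp \cite{Kar76} raised the problem of reaching $(1+\eps)\log n$ in polynomial time, and this is conjectured to be impossible. A proof would imply $\mathsf{P}\neq\mathsf{NP}$. The conjecture has therefore been studied for restricted algorithms, such as the Metropolis process \cite{Jer92}, low-degree polynomials \cite{HS25} and online algorithms \cite{GKW25}.

Small-depth circuits are a basic test case, since they are a general model of parallel computation for which unconditional lower bounds are possible. Rossman \cite{Ros08} proved that constant-depth circuits need size $\omega(n^{k/4})$ to detect cliques of fixed size $k$ in the sparse graph $G(n,n^{-2/(k-1)})$. This is a scaled-down analogue of finding a \emph{maximum} clique. Karp's problem concerns a dense graph, a growing clique size, and a target so far below the maximum that there are $n^{\Theta(\log n)}$ solutions. We settle it for small-depth circuits.

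\begin{Theorem*}[Informal version of Theorems~\ref{thm:ach} and \ref{thm:imp}]
Fix $0<\eps<1$ and $\eta>0$. The following hold in $G(n,1/2)$.
\begin{itemize}
\item Circuits of polynomial size and depth $O(\sqrt{\log n})$ find a clique of size $(1-\eps)\log n$ with high probability.
\item Circuits of constant depth and size $n^{(\eps^2/2+\eta)\log n}$ find a clique of size $(1+\eps)\log n$ with high probability.
\item Circuits of depth $o(\log n/\log\log n)$ and size $n^{(\eps^2/2-\eta)\log n}$ find a clique of size $(1+\eps)\log n$ with probability at most $n^{-(\eta-o(1))\log n}$.
\end{itemize}
\end{Theorem*}

The circuit in the second item runs the greedy algorithm many times in parallel. Thus, in small depth, nothing improves on the exponent obtained by restarting the greedy algorithm.

\subsubsection*{Detecting Planted Cliques}

In the planted clique problem \cite{Jer92,Kuc95}, one must distinguish $G(n,1/2)$ from the same graph with a clique added on $\kappa$ random vertices. Polynomial-time algorithms are known for $\kappa=\Omega(\sqrt n)$ \cite{AKS98}. The planted clique conjecture asserts that there is none for $\kappa\le n^{1/2-\eps}$. For small-depth circuits we prove that the problem is hard even far above $\sqrt n$.

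\begin{Theorem*}[Informal version of Theorem~\ref{thm:planted}]
Fix $0<\gamma<1$ and $\eta>0$, and let $\kappa=\lceil n^{1-\gamma}\rceil$.
\begin{itemize}
\item Circuits of constant depth and size $n^{(\gamma^2/2+\eta)\log n}$ detect a planted $\kappa$-clique in $G(n,1/2)$ with advantage $1-o(1)$.
\item Circuits of depth $o(\log n/\log\log n)$ and size $n^{(\gamma^2/2-\eta)\log n}$ have advantage $o(1)$.
\end{itemize}
\end{Theorem*}

To the best of our knowledge, no superpolynomial lower bound for circuits of arbitrary constant depth was known for either problem in $G(n,1/2)$. Both conjectures remain open for unrestricted polynomial-time algorithms.

\subsection{Relation to Prior Work}

\paragraph{Overlap gaps.}
Gamarnik and Sudan \cite{GS14} introduced the method of showing that a stable algorithm, run on correlated inputs, would produce a configuration that is too unlikely to exist. Rahman and Vir\'ag \cite{RV17} and Wein \cite{Wei22} used it to find the exact thresholds of local and low-degree algorithms for independent sets in sparse random graphs. Dhawan and Wang \cite{DW24} found the low-degree threshold in sparse $r$-uniform hypergraphs, which lies a factor $r^{1/(r-1)}$ below the optimum. Our argument resembles theirs in outline. In dense models, Huang and Sellke \cite{HS25} treat polynomials of degree $o(\log^2 n)$, and \cite{GKW25,DDK26} treat online algorithms. The low-degree bounds do not imply ours, because the polynomials that approximate a circuit of size $S$ and depth $d$ have degree $(\log S)^{\Theta(d)}$ in general.

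\paragraph{Circuit lower bounds for cliques.}
The closest earlier work is Rossman's \cite{Ros08}, which improved a worst-case bound of Beame \cite{Bea90}. Rossman replaces large gates by binary ones and finds a gate that depends on a medium-sized part of a planted clique. We use this bottleneck idea. Amano \cite{Ama10} gave nearly matching circuits and an extension to hypergraphs, and Li, Razborov and Rossman \cite{LRR17} treated general patterns. These average-case results concern patterns of fixed size in polynomially sparse graphs. Gamarnik, Jagannath and Wein \cite{GJW24} used overlap gaps to prove depth lower bounds for near-optimal independent sets, of linear size, in graphs of constant average degree. Gamarnik, Mossel and Zadik \cite{GMZ23} derived circuit lower bounds from sharp thresholds, including for a variant of planted clique with very high edge density.

\paragraph{Planted cliques.}
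In $G(n,1/2)$, lower bounds for planted clique are known for statistical query algorithms \cite{FGRVX17} and for the sum-of-squares hierarchy \cite{BHKKMP19}, among other models. These models are incomparable with small-depth circuits.

\subsection{The Circuit Framework}

A \emph{circuit} takes as inputs the edge indicators $A_e$ of an $r$-uniform hypergraph on $[n]$. It consists of AND and OR gates of arbitrary positive fan-in, and any wire may be negated at no cost. Its \emph{size} $S$ is the number of wires, including the output wires. Its \emph{depth} $d$ is the largest number of gates on a path. No uniformity is assumed. By averaging, our lower bounds also cover randomized circuits.

\begin{Definition}
A circuit with $k\lceil\log n\rceil$ output wires \emph{finds a $k$-clique} in $H$ if its output, read as $k$ vertex names in binary, lists $k$ distinct vertices that form a clique of $H$.
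\end{Definition}

For $k=O(\log n)$, an indicator vector with $k$ ones can be converted to a list of names in constant depth and polynomial size \cite{FKPS85}, so the output format does not matter. Counting gates instead of wires changes our quasipolynomial exponents by a factor of at most $2$.

\begin{Definition}
A sample of $\Hp$ is obtained from a sample of $\Hr$ by adding all edges inside a uniformly random set of $\kappa$ vertices. The \emph{advantage} of a circuit with one output wire is the absolute difference between its acceptance probabilities under $\Hp$ and $\Hr$.
\end{Definition}

\subsection{Main Results}

For real $N\geq 1/p$ and integer $i\ge0$, define
\[
\Phi_N(i)=N^i p^{\binom ir},\qquad j(N)=\min\Big\{i\geq 0: Np^{\binom{i}{r-1}}<1\Big\}.
\]
Thus $\Phi_n(i)$ is essentially the expected number of ordered $i$-cliques. The function $\Phi_N$ is maximized at $j(N)$, and $j(N)\ge r$. For fixed $r$ and $p$, put
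\[
k_0=\big((r-1)!\,\log_{1/p}n\big)^{1/(r-1)},\qquad
I(\alpha)=\frac{\alpha^r-1}{r}-(\alpha-1),\qquad
J(\gamma)=\frac{r-1}{r}\,\gamma^{r/(r-1)}.
\]
The greedy algorithm reaches size about $k_0$, and the largest clique has size about $r^{1/(r-1)}k_0$. For $G(n,1/2)$ we have $k_0=\log n$, $I(1+\eps)=\eps^2/2$ and $J(\gamma)=\gamma^2/2$.

\begin{Theorem}[Achievability result for $\Hr$]\label{thm:ach}
Fix $r\geq2$, $p\in(0,1)$ and $\alpha,\eta>0$, and let $k=\lceil\alpha k_0\rceil$. In each of the following cases there are circuits that find a $k$-clique in $\Hr$ with probability $1-o(1)$.
\begin{enumerate}
\item[(i)] If $\alpha<1$, they have size $n^{O(1)}$ and depth $O(\sqrt{\log n})$.
\item[(ii)] If $1<\alpha<r^{1/(r-1)}$, they have size at most $n^{(I(\alpha)+\eta)k_0}$ and depth $O(1)$.
\end{enumerate}
\end{Theorem}

\begin{Theorem}[Impossibility result for $\Hr$]\label{thm:imp}
Let $r\geq2$, $1/n\le p<1$ and $j=j(n)<k\le n$. A circuit of size $S$ and depth $d$ finds a $k$-clique in $\Hr$ with probability at most
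\begin{equation}\label{eq:main}
2S\,\Lambda^{2j}\,\frac{\Phi_n(k)}{\Phi_n(j)},\qquad\text{where }\ \Lambda=(10t)^{d+4},\quad t=\lceil\log S\rceil+2k\lceil\log(n+1)\rceil .
\end{equation}
In particular, fix $r$, $p$, $\alpha>1$ and $\eta>0$, and let $k=\lceil\alpha k_0\rceil$. If $d=o(\log n/\log\log n)$ and $S\le n^{(I(\alpha)-\eta)k_0}$, then the success probability is at most $n^{-(\eta-o(1))k_0}$.
\end{Theorem}

The bound \eqref{eq:main} does not require $p$ to be constant. For example, with $r=2$, fixed $k\ge 4$ and $p=n^{-2/(k-1)}$, it gives a lower bound of $n^{k/4-o(1)}$ for the search version of Rossman's problem.

\begin{Theorem}[Threshold for planted cliques]\label{thm:planted}
Fix $r\geq2$, $p\in(0,1)$, $\gamma\in(0,1]$ and $\eta>0$. Let $\kappa=n^{1-\gamma+o(1)}$ with $\kappa\geq\log^3n$.
\begin{enumerate}
\item[(i)] There are circuits of depth $O(1)$ and size at most $n^{(J(\gamma)+\eta)k_0}$ with advantage $1-o(1)$.
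\item[(ii)] Circuits of depth $o(\log n/\log\log n)$ and size at most $n^{(J(\gamma)-\eta)k_0}$ have advantage at most $n^{-\gamma(1-1/r)+o(1)}$.
\end{enumerate}
\end{Theorem}

\subsection{Proof Overview}

\paragraph{Cliques in $\Hr$.}
The impossibility proof of \cite{DW24} has four steps. One builds a correlated family of inputs by resampling. One shows that the algorithm is stable on this family. One stops the first time that a set crosses a size threshold. Finally, a first moment bound forbids the resulting overlapping sets, and the threshold appears as the maximizer of the first moment exponent. Our proof has four analogous steps but differs in how each is carried out. The output has only $O(\log n)$ vertices, so it need not move gradually when the input does.

We give each vertex a spare copy with fresh edges. Each set $Y$ of vertices then defines an input $H_Y$, in which the vertices of $Y$ are replaced by their spare copies. Every gate becomes a multilinear polynomial in the indicator vector of $Y$, and we call the supports of its monomials \emph{active sets}. Stability means that a gate has only about $\Lambda^{i}$ active sets of size $i$. This follows from the switching lemma, by the kind of argument used to bound Fourier coefficients of circuits \cite{Man95,Tal17}.

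Two choices are essential here. First, there is one variable for each vertex. With one variable for each edge, the loss in $G(n,1/2)$ would be $\Lambda^{\Theta(k^2)}$, which is larger than any possible gain. Second, we count monomials and not sets of relevant variables. An addressing function has $2^{\Omega(k^2)}$ sets of $k$ variables on which it fully depends, and this would also be too many.

Suppose that the circuit outputs a clique $K$ on input $H_K$. In the main case, we take the first binary operation that has an active subset of $K$ of size more than $j$. This subset is the union of two active sets $X_1,X_2$ of size at most $j$, and by stability there are few such pairs. Their activity does not depend on any edge of $K$ that lies inside neither $X_1$ nor $X_2$. Paying for all these edges gives the factor $\Phi_n(k)/\Phi_n(j)$, however $X_1$ and $X_2$ overlap.

\paragraph{Planted cliques.}
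Here we add every edge whose vertices are all spare copies. Then $H_\varnothing$ is a null instance and $H_K$ is a planted one. The same first crossing occurs, and we bound the probability that the two active sets both fall inside the random set $K$.

\subsection{Concluding Remarks}

Every polynomial-size formula has an equivalent circuit of polynomial size and depth $O(\log n/\log\log n)$ \cite{CSV84}. Extending either impossibility result to all such depths would therefore give a superpolynomial formula lower bound for an explicit problem, which is a long-standing open question.

Two other questions seem more approachable. We do not know the least depth at which polynomial-size circuits reach $(1-\eps)\log n$ in $G(n,1/2)$. We also do not know whether the lower bounds survive the addition of parity gates, for which our stability lemma is false.

\section{Preliminaries}

\subsection{Notation and Moment Estimates}

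Asymptotic notation refers to $n\to\infty$, and implicit constants may depend on the fixed parameters. For sets $X_1,X_2$, let $e(X_1,X_2)$ be the number of $r$-sets contained in at least one of them. The ratios
\[
\rho_i=\frac{\Phi_N(i+1)}{\Phi_N(i)}=Np^{\binom{i}{r-1}}
\]
are nonincreasing in $i$, and $\rho_i\geq1$ exactly when $i<j(N)$. Hence, for every $k$,
\begin{equation}\label{eq:prod}
\prod_{i<k}\max\{1,\rho_i\}\le\Phi_N(j(N)).
\end{equation}

\begin{Lemma}\label{lem:overlap}
Let $N\geq1/p$ and $j=j(N)$. If $|X_1|,|X_2|\le j\le|X_1\cup X_2|$, then
\[
N^{|X_1\cup X_2|}\,p^{e(X_1,X_2)}\geq\Phi_N(j).
\]
\end{Lemma}

\begin{proof}
Let $a=|X_1|$, $b=|X_2|$ and $c=|X_1\cap X_2|$. By inclusion--exclusion, the left side equals $\Phi_N(a)\Phi_N(b)/\Phi_N(c)$. We have $b-c\geq j-a$ and $c\le a$, and $\rho_i\geq1$ for $i<b$. Therefore
\[
\frac{\Phi_N(b)}{\Phi_N(c)}=\prod_{i=c}^{b-1}\rho_i\ \geq\prod_{i=c}^{c+j-a-1}\rho_i\ \geq\ \prod_{i=a}^{j-1}\rho_i=\frac{\Phi_N(j)}{\Phi_N(a)}.\qedhere
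\]
\end{proof}

Now fix $r$ and $p$, and let $N=n^{\gamma+o(1)}$ with $\gamma>0$. The definition of $k_0$ gives $j(N)=(\gamma^{1/(r-1)}+o(1))k_0$. It also gives $\Phi_N(i)=n^{(\gamma\alpha-\alpha^r/r+o(1))k_0}$ when $i=(\alpha+o(1))k_0$. Consequently, for $k=\lceil\alpha k_0\rceil$,
\begin{equation}\label{eq:asym}
\frac{\Phi_n(j(n))}{\Phi_n(k)}=n^{(I(\alpha)+o(1))k_0}\qquad\text{and}\qquad\Phi_N(j(N))=n^{(J(\gamma)+o(1))k_0}.
\end{equation}

Finally, let $Z$ count the $k$-cliques of $\mathcal H_r(N,p)$, where $N$ is an integer. Two independent random $k$-sets share at least $i$ vertices with probability at most $\binom ki(k/N)^i$. Thus
\begin{equation}\label{eq:var}
\frac{\operatorname{Var}Z}{(\E Z)^2}\le\sum_{i=r}^k\frac{k^{2i}}{\Phi_N(i)}.
\end{equation}

\subsection{Circuits as Sequences of Binary Operations}

Consider a circuit of size $S$ with $m$ output wires. For a gate $g$, order its incoming wires and let $g_i$ be the AND or OR, as appropriate, of the first $i$ of them. We call $g_i$ a \emph{partial gate}. Similarly, let $O_i\in\{0,1\}^i$ be the tuple of the first $i$ output bits, and let $O=O_m$. The \emph{nodes} of the circuit are the functions $g_i$ and $O_i$ with $i\geq1$. There is one node for each wire, so there are $S$ nodes. The \emph{sources} are the inputs $A_e$ and the constant functions $g_0$ and $O_0$.

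List the partial gates in topological order, followed by $O_1,\dots,O_m$. Each node $f$ has the form $\varphi(f_1,f_2)$, where $f_1$ and $f_2$ are sources or earlier nodes. We call $f_1,f_2$ the \emph{parents} of $f$.

A \emph{$\lambda$-random restriction} treats each variable independently, leaving it free with probability $\lambda$ and otherwise fixing it to a uniform bit. Our only tool from circuit complexity is the following theorem.

\begin{Theorem}[Switching lemma {\cite{Has86}}; see {\cite[Section 4.5]{OD14}}]\label{thm:switch}
If $F$ is a DNF or CNF of width at most $w$, then under a $\lambda$-random restriction, $F$ has decision tree depth at least $t$ with probability at most $(5\lambda w)^t$.
\end{Theorem}

\subsection{Interpolation Cubes and Stable Circuits}

\begin{Definition}[Interpolation cube]
Let $\Hh$ be a hypergraph on $[n]\times\{0,1\}$ whose potential edges are the $r$-sets with distinct first coordinates. For $x\in\{0,1\}^n$, let $H^x$ be the hypergraph on $[n]$ in which $e$ is an edge if and only if $\{(v,x_v):v\in e\}\in\Hh$. Given a base point $z\in\{0,1\}^n$, call $(v,1-z_v)$ the \emph{spare copy} of $v$, and write $H_Y=H^{z\oplus\mathbf 1_Y}$ for $Y\subseteq[n]$.

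In the \emph{random cube}, each potential edge of $\Hh$ is present independently with probability $p$, and $z$ is uniform and independent of $\Hh$.
\end{Definition}

In the random cube, $H_Y\sim\Hr$ for each fixed $Y$. For an $r$-set $e\subseteq[n]$, let $\bar e$ be the potential edge formed by the spare copies of its vertices. A set $K$ is a clique of $H_K$ exactly when $\bar e\in\Hh$ for all $e\subseteq K$. Let $\mathcal E(X)$ be the set of potential edges that contain no spare copy of a vertex outside $X$. We will use the following fact repeatedly:
\begin{equation}\label{eq:local}
(H_Y)_{Y\subseteq X}\text{ is determined by $z$ and }\Hh\cap\mathcal E(X),\qquad\text{and}\qquad\bar e\in\mathcal E(X)\iff e\subseteq X.
\end{equation}

Let $f$ be a function from hypergraphs on $[n]$ to a finite set $\Omega$. Write $[\omega]$ for the standard basis vector of $\mathbb R^\Omega$ indexed by $\omega$, and define
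\[
\partial_Xf=\sum_{Y\subseteq X}(-1)^{|X\setminus Y|}\,[f(H_Y)].
\]
By M\"obius inversion, these vectors are the coefficients of the unique multilinear expansion
\begin{equation}\label{eq:expand}
[f(H^{z\oplus y})]=\sum_{X\subseteq[n]}\partial_Xf\prod_{v\in X}y_v,\qquad y\in\{0,1\}^n.
\end{equation}
We say that $X$ is \emph{active} for $f$ if $\partial_Xf\neq0$. This depends only on $(H_Y)_{Y\subseteq X}$. Let $M_i(f)$ be the number of active sets of size at most $i$.

\begin{Definition}
A \emph{$j$-crossing} of a circuit is a triple $(f,X_1,X_2)$ such that $f$ is a node with parents $f_1,f_2$, the set $X_1$ is active for $f_1$, the set $X_2$ is active for $f_2$, and
\[
|X_1|,|X_2|\le j<|X_1\cup X_2|.
\]
\end{Definition}

\begin{Lemma}\label{lem:cross}
The following hold for every $\Hh$ and $z$.
\begin{enumerate}
\item[(a)] If $X$ is minimal under inclusion subject to $f(H_X)=\omega$, then $X$ is active for $f$.
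\item[(b)] If $j\geq r$ and the output $O$ has an active set $X$ with $|X|>j$, then there is a $j$-crossing $(f,X_1,X_2)$ with $X_1\cup X_2\subseteq X$.
\end{enumerate}
\end{Lemma}

\begin{proof}
In (a), the $\omega$-coordinate of $\partial_Xf$ equals $1$.

For (b), let $f=\varphi(f_1,f_2)$ be the first node that has an active set $X'\subseteq X$ with $|X'|>j$. Extend $([\omega_1],[\omega_2])\mapsto[\varphi(\omega_1,\omega_2)]$ to a bilinear map $B$. Apply $B$ to the expansions \eqref{eq:expand} of $f_1$ and $f_2$ and use $y_v^2=y_v$. This gives
\[
\partial_{X'}f=\sum_{X_1\cup X_2=X'}B(\partial_{X_1}f_1,\partial_{X_2}f_2).
\]
Some term is nonzero, so $X'=X_1\cup X_2$ with $X_1$ active for $f_1$ and $X_2$ active for $f_2$. The active sets of $A_e$ are subsets of $e$, and a constant function has only the empty active set. Together with the choice of $f$, this shows that $|X_1|,|X_2|\le j$.
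\end{proof}

\begin{Definition}
A circuit is \emph{$(\Lambda,j)$-stable} if $\E_z[M_i(f)^2]\le\Lambda^{2i}$ for every fixed $\Hh$, every node or source $f$, and every $1\le i\le j$. Here $z$ is uniform.
\end{Definition}

By the Cauchy--Schwarz inequality, a $(\Lambda,j)$-stable circuit of size $S$ satisfies, in the random cube,
\begin{equation}\label{eq:fewcross}
\E[\text{number of $j$-crossings}]\le\sum_{f}\E[M_j(f_1)M_j(f_2)]\le S\Lambda^{2j}.
\end{equation}

\begin{Lemma}\label{lem:stable}
Consider a circuit of size $S$ and depth $d$ with $m$ output wires. Let $t$ be an integer with $t\geq\max\{r,\ m,\ \log S+2j\log(n+1)\}$. Then the circuit is $((10t)^{d+4},j)$-stable.
\end{Lemma}

\begin{proof}
Fix $\Hh$, and regard each node and source $f$ as the function $x\mapsto f(H^x)$ on $\{0,1\}^n$. Let $\lambda=(10t)^{-d}$. Let $U\subseteq[n]$ contain each vertex independently with probability $\lambda$, independently of $z$. Fixing $x_v=z_v$ for $v\notin U$ is a $\lambda$-random restriction. Let $\mathcal G$ be the event that every partial gate has a decision tree of depth at most $t$ under this restriction.

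We first bound the probability that $\mathcal G$ fails. Generate the restriction as a composition of $d$ independent $1/(10t)$-random restrictions. Each input $A_e$ depends on at most $r\le t$ variables. Suppose that after $\ell-1$ stages all partial gates of depth less than $\ell$ have decision trees of depth at most $t$. A partial gate of depth $\ell$ is then an AND or an OR of such trees, so it is a CNF or DNF of width at most $t$. By Theorem~\ref{thm:switch}, it fails to have a decision tree of depth at most $t$ after stage $\ell$ with probability at most $2^{-t}$. Later stages do not increase decision tree depth. Hence
\[
\P[\mathcal G^c]\le S2^{-t}\le(n+1)^{-2j}.
\]

On $\mathcal G$, every restricted node or source $f$ has a decision tree of depth at most $T=t^2$. For the tuples $O_i$, run the trees of their at most $m\le t$ bits in turn. We may assume that no path queries a variable twice. Write $x=z\oplus y$, where $y$ is supported on $U$. For a leaf $\ell$ with value $\omega_\ell$, let $P_\ell^0$ and $P_\ell^1$ be the sets of variables on its path with $y_v=0$ and $y_v=1$, respectively. Then
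\[
[f(H^{z\oplus y})]=\sum_\ell[\omega_\ell]\prod_{v\in P_\ell^1}y_v\prod_{v\in P_\ell^0}(1-y_v).
\]
Comparing with \eqref{eq:expand}, every active set $X\subseteq U$ satisfies $P^1_\ell\subseteq X\subseteq P^0_\ell\cup P^1_\ell$ for some leaf $\ell$. A leaf is determined by the positions along its path at which $y_v=1$. So at most $(T+1)^i$ leaves have $|P_\ell^1|\le i$, and each of them accounts for at most $(T+1)^i$ sets of size at most $i$.

Let $M_i^U(f)$ count the active subsets of $U$ of size at most $i$. We have shown that $M_i^U(f)\le(T+1)^{2i}$ on $\mathcal G$, and $M_i^U(f)\le(n+1)^i$ always. Given $z$, any two sets of size at most $i$ both lie in $U$ with probability at least $\lambda^{2i}$. Therefore, for $1\le i\le j$,
\[
\lambda^{2i}\,\E_z[M_i(f)^2]\le\E_{z,U}[M_i^U(f)^2]\le(t^2+1)^{4i}+1\le(10t)^{8i}.\qedhere
\]
\end{proof}

\section{Cliques in $\Hr$}

We first construct the circuits of Theorem~\ref{thm:ach}. We then bound the expected number of two forbidden structures, and show that a successful circuit must produce one of them.

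\subsection{Proof of the Achievability Result}

For $Y\subseteq[n]$, let $\Gamma(Y)$ be the set of vertices $v\notin Y$ such that $e\cup\{v\}$ is an edge for every $(r-1)$-subset $e$ of $Y$. In $\Hr$, the size of $\Gamma(Y)$ is binomial with parameters $n-|Y|$ and $p^{\binom{|Y|}{r-1}}$.

A \emph{greedy run} of length $k$ is specified by $k$ linear orders on $[n]$. At step $i$ it lets $v_i$ be the first vertex of $\Gamma(\{v_1,\dots,v_{i-1}\})$ in the $i$th order, and it fails if this set is empty. A successful run produces a clique. If the orders are uniform and independent, then the run produces a given ordered clique $(v_1,\dots,v_k)$ with probability
\begin{equation}\label{eq:run}
\prod_{i=0}^{k-1}|\Gamma(\{v_1,\dots,v_i\})|^{-1}.
\end{equation}

\begin{Lemma}\label{lem:runs}
Let $k=O(\log n)$ and $1\le D\le k$, and fix $R$ greedy runs of length $k$. There is a circuit of depth $O(D)$ and size $R^{1+2/D}n^{k/D+O(1)}$ that decides whether some run succeeds and, if so, outputs its clique.
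\end{Lemma}

\begin{proof}
Split each run into at most $D$ blocks of at most $\lceil k/D\rceil$ steps. Represent each $v_i$ by $n$ indicator bits, all zero after a failure. Suppose that $v_1,\dots,v_h$ have been computed and that the next block has $s$ steps. For each tuple $(u_1,\dots,u_s)$, test that the run has not failed and that, for each $\ell\le s$, the vertex $u_\ell$ is the first element of $\Gamma(\{v_1,\dots,v_h,u_1,\dots,u_{\ell-1}\})$ in the appropriate order.

Membership in such a set is an AND of distinctness tests and at most $k^{r-1}$ edge tests. Each edge test is an OR over at most $n^{r-1}$ possible values of the vertices $v_i$ involved. So the test for one tuple has constant depth and polynomial size. At most one tuple passes, and the new indicator bits are ORs over tuples. Thus one run takes depth $O(D)$ and size $n^{k/D+O(1)}$, including the conversion to binary names.

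To select a successful run, use a tree with $D$ levels and fan-in $F=\lceil R^{1/D}\rceil$. Each tree vertex forwards the output of its first successful child, using constant depth and $O(F^2k\log n)$ wires. There are at most $DR$ tree vertices.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ach}]
(i) Let $\eps=(1-\alpha)/2$. For large $n$ we have $p^{\binom{k}{r-1}}\geq n^{-1+\eps}$. Hence a fixed set of $n^{1-o(1)}$ vertices misses $\Gamma(Y)$, for a fixed $Y$ with $|Y|<k$, with probability at most $\exp(-n^{\eps-o(1)})$. There are only $n^{O(\log n)}$ such sets $Y$.

If $r\geq3$, it follows that a single greedy run succeeds with high probability. Since $k=O(\sqrt{\log n})$, Lemma~\ref{lem:runs} with $R=1$ and $D=k$ gives the circuit.

If $r=2$, let $s=\lceil\sqrt{\log n}\rceil$ and $b=\lceil p^{-s}\rceil=n^{o(1)}$. We use $\lceil k/s\rceil$ phases, and give each phase its own $b$ disjoint buckets of $n^{1-o(1)}$ vertices. In a phase, take from each bucket the first common neighbor of the current clique. Then search these $b$ vertices exhaustively for an $s$-clique and add the first one found. As $b^s=n^{O(1)}$, each phase has constant depth and polynomial size.

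By the first paragraph, with high probability all the required common neighbors exist. The edges among the $b$ chosen vertices play no part in choosing them, so they form a copy of $G(b,p)$. By \eqref{eq:var}, this graph lacks an $s$-clique with probability at most $\sum_{i\geq2}(s^2p^{s/2})^i=o(1/k)$. A union bound over the phases completes the proof of (i).

(ii) For $i\le k$ we have $\binom ir/i\le k^{r-1}/r!=(\alpha^{r-1}/r+o(1))\log_{1/p}n$. Since $\alpha^{r-1}<r$, there is a constant $c>0$ with $\Phi_n(i)\geq n^{ci}$ for all $i\le k$. By \eqref{eq:var} and Chebyshev's inequality, with high probability there are at least $\Phi_n(k)/4$ ordered $k$-cliques.

A binomial variable with mean $\mu$ is at least $x\geq6\mu$ with probability at most $2^{-x}$. Put $B=(k+1)\lceil\log(n+1)\rceil$. By a union bound, with high probability
\[
|\Gamma(Y)|\le6B\max\Big\{1,\,np^{\binom{|Y|}{r-1}}\Big\}\qquad\text{for all $Y$ with }|Y|<k.
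\]
When both events hold, \eqref{eq:run} and \eqref{eq:prod} show that a random run succeeds with probability at least
\[
\theta=\frac{\Phi_n(k)}{4(6B)^k\,\Phi_n(j(n))}.
\]
Then $R=\lceil n/\theta\rceil$ independent runs all fail with probability at most $e^{-n}$. By averaging, some fixed choice of $R$ runs succeeds on $\Hr$ with probability $1-o(1)$. By \eqref{eq:asym}, $R=n^{(I(\alpha)+o(1))k_0}$. Apply Lemma~\ref{lem:runs} with $D$ a sufficiently large constant.
\end{proof}

\subsection{Forbidden Structures}

In this subsection we work in the random cube. We assume that $p\ge1/n$ and $j=j(n)<k$, and we fix a $(\Lambda,j)$-stable circuit of size $S$ with $k\lceil\log n\rceil$ output wires. The first structure is a crossing that extends to a clique.

\begin{Proposition}\label{prop:forbid}
Let $Z_1$ count the tuples $(f,X_1,X_2,K)$ such that $(f,X_1,X_2)$ is a $j$-crossing, $K\supseteq X_1\cup X_2$ has size $k$, and $K$ is a clique of $H_K$. Then
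\[
\E Z_1\le S\Lambda^{2j}\,\Phi_n(k)/\Phi_n(j).
\]
\end{Proposition}

\begin{proof}
Fix a node $f$ and sets $X_1,X_2$ with $|X_1|,|X_2|\le j<|X_1\cup X_2|\le k$, and condition on $z$. By \eqref{eq:local}, the event that $(f,X_1,X_2)$ is a crossing is determined by the edges in $\mathcal E(X_1)\cup\mathcal E(X_2)$.

There are at most $n^{k-|X_1\cup X_2|}$ choices for $K$. For $K$ to be a clique of $H_K$, the edge $\bar e$ must be present for each of the $\binom kr-e(X_1,X_2)$ sets $e\subseteq K$ that lie in neither $X_1$ nor $X_2$. By \eqref{eq:local}, none of these edges belongs to $\mathcal E(X_1)\cup\mathcal E(X_2)$. So, given that the triple is a crossing, the expected number of valid $K$ is at most
\[
n^{k-|X_1\cup X_2|}\,p^{\binom kr-e(X_1,X_2)}\le\frac{\Phi_n(k)}{\Phi_n(j)},
\]
by Lemma~\ref{lem:overlap}. Sum over triples and apply \eqref{eq:fewcross}.
\end{proof}

The second structure is a clique that the circuit names after only a few of its vertices have been resampled.

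\begin{Lemma}\label{lem:early}
Let $Z_2$ count the pairs $X\subseteq K$ such that $|X|\le j$, $|K|=k$, the set $X$ is active for $O$, the output $O(H_X)$ lists $K$, and $K$ is a clique of $H_K$. Then
\[
\E Z_2\le\Lambda^{j}\,\Phi_n(k)/\Phi_n(j).
\]
\end{Lemma}

\begin{proof}
Fix $X$ with $|X|\le j$, and condition on $z$ and $\Hh\cap\mathcal E(X)$. This determines whether $X$ is active, and it determines the only possible $K$. The edges $\bar e$ with $e\subseteq K$ and $e\not\subseteq X$ are still unexposed. They are all present with probability at most $p^{\binom kr-\binom jr}\le\Phi_n(k)/\Phi_n(j)$. Sum over $X$ and use $\E M_j(O)\le\Lambda^j$.
\end{proof}

\subsection{Proof of the Intractability Result}

\begin{proof}[Proof of Theorem~\ref{thm:imp}]
Since $k>j\geq r$, the value of $t$ in \eqref{eq:main} satisfies the hypothesis of Lemma~\ref{lem:stable}. So the circuit is $(\Lambda,j)$-stable.

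In the random cube, call a $k$-set $K$ \emph{successful} if $O(H_K)$ lists $K$ and $K$ is a clique of $H_K$. For each fixed $K$ we have $H_K\sim\Hr$. Hence
\begin{align*}
\P_{H\sim\Hr}[\text{the circuit finds a $k$-clique}]
&=\sum_K\P_{H\sim\Hr}[O(H)\text{ lists $K$, and $K$ is a clique of $H$}]\\
&=\E[\text{number of successful sets}].
\end{align*}

Let $K$ be successful, and choose a minimal $X\subseteq K$ with $O(H_X)=O(H_K)$. By Lemma~\ref{lem:cross}(a), $X$ is active for $O$. If $|X|\le j$, then $(X,K)$ is counted by $Z_2$. If $|X|>j$, then Lemma~\ref{lem:cross}(b) gives a crossing $(f,X_1,X_2)$ with $X_1\cup X_2\subseteq K$, and $(f,X_1,X_2,K)$ is counted by $Z_1$. Distinct successful sets give distinct tuples, so there are at most $Z_1+Z_2$ successful sets. Proposition~\ref{prop:forbid} and Lemma~\ref{lem:early} now give \eqref{eq:main}.

Under the hypotheses of the last assertion, $j=(1+o(1))k_0<k$ and $t=O(\log^2n)$. Thus $\Lambda=2^{O((d+4)\log\log n)}=n^{o(1)}$ and $\Lambda^{2j}=n^{o(k_0)}$. The assertion follows from \eqref{eq:main} and \eqref{eq:asym}.
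\end{proof}

\section{Planted Cliques in $\Hp$}

Throughout this section, $N=n/\kappa\geq1/p$ and $j=j(N)$.

\subsection{Proof of the Achievability Result}

\begin{proof}[Proof of Theorem~\ref{thm:planted}(i)]
Let $k=\lceil3k_0\rceil$. Since $3<3^r/r$, we have $\Phi_n(k)=o(1)$, so with high probability $\Hr$ has no $k$-clique. We perform greedy runs of length $k$ on the subhypergraph induced by the first $n'=\lceil k^2N\rceil$ vertices, and accept if some run succeeds. Note that $n'\le n$ for large $n$, because $\kappa\geq\log^3n$. This test rejects $\Hr$ with high probability.

Under $\Hp$, the number of planted vertices among the first $n'$ is hypergeometric with mean $(1+o(1))k^2$. With high probability it lies between $k$ and $2k^2$. Condition on such a planted set, and let $v_1,\dots,v_k$ be its first $k$ vertices. Each unplanted vertex belongs to $\Gamma(\{v_1,\dots,v_i\})$ with probability $p^{\binom i{r-1}}$. By Markov's inequality and a union bound, with probability at least $1-1/k$ we have
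\[
|\Gamma(\{v_1,\dots,v_i\})\cap[n']|\le2k^2+k^2n'p^{\binom{i}{r-1}}\le4k^4\max\Big\{1,\,Np^{\binom i{r-1}}\Big\}\qquad\text{for all }i<k.
\]
By \eqref{eq:run} and \eqref{eq:prod}, a random run then succeeds with probability at least $(4k^4)^{-k}/\Phi_N(j)$. Take $R=\lceil n(4k^4)^k\Phi_N(j)\rceil$ independent runs and fix them by averaging. By \eqref{eq:asym}, $R=n^{(J(\gamma)+o(1))k_0}$. Lemma~\ref{lem:runs} with a large constant $D$ gives the circuit.
\end{proof}

\subsection{Forbidden Structures}

Start from the random cube $(\Hh,z)$, and let $\Hh^+$ be obtained by adding $\bar e$ for every $r$-set $e\subseteq[n]$. We call $(\Hh^+,z)$ the \emph{planted cube} and write $H_Y^+$ for its hypergraphs. Let $K$ be an independent uniform $\kappa$-subset of $[n]$. Then
\begin{equation}\label{eq:couple}
H^+_\varnothing\sim\Hr\qquad\text{and}\qquad H^+_K\sim\Hp.
\end{equation}

\begin{Proposition}\label{prop:planted}
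For a $(\Lambda,j)$-stable circuit of size $S$, the following hold in the planted cube.
\begin{enumerate}
\item[(a)] With probability at least $1-S\Lambda^{2j}/\Phi_N(j)$, no $j$-crossing $(f,X_1,X_2)$ has $X_1\cup X_2\subseteq K$.
\item[(b)] With probability at least $1-2\Lambda N^{-(1-1/r)}$, the output has no active set $X\subseteq K$ with $1\le|X|\le j$.
\end{enumerate}
\end{Proposition}

\begin{proof}
Fix sets $X_1,X_2$, and let $\mathcal A$ be an event determined by $z$ and the edges in $\mathcal E(X_1)\cup\mathcal E(X_2)$. By \eqref{eq:local}, the planted cube on these edges is distributed as the random cube conditioned on the presence of $e(X_1,X_2)$ specified edges. Moreover, $K$ is independent of the cube and contains $X_1\cup X_2$ with probability at most $N^{-|X_1\cup X_2|}$. Writing $\P^+$ for probability in the planted cube and $\P$ for probability in the random cube, we obtain
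\begin{equation}\label{eq:change}
\P^+[\mathcal A\text{ and }X_1\cup X_2\subseteq K]\le\frac{\P[\mathcal A]}{N^{|X_1\cup X_2|}\,p^{e(X_1,X_2)}}.
\end{equation}

For (a), let $\mathcal A$ be the event that $(f,X_1,X_2)$ is a $j$-crossing. The denominator in \eqref{eq:change} is at least $\Phi_N(j)$ by Lemma~\ref{lem:overlap}. Sum over triples and apply \eqref{eq:fewcross}.

For (b), take $X_1=X_2=X$ with $|X|=i\le j$, and let $\mathcal A$ be the event that $X$ is active for $O$. The denominator is now $\Phi_N(i)$. Since $Np^{\binom{i-1}{r-1}}\geq1$ and $\binom ir=\frac ir\binom{i-1}{r-1}$, we have $\Phi_N(i)\geq N^{(1-1/r)i}$. So the failure probability is at most
\[
\sum_{i=1}^j\frac{\E M_i(O)}{\Phi_N(i)}\le\sum_{i=1}^j\big(\Lambda N^{-(1-1/r)}\big)^i.
\]
If $\Lambda N^{-(1-1/r)}\le1/2$, this is at most $2\Lambda N^{-(1-1/r)}$. Otherwise (b) is trivial.
\end{proof}

\subsection{Proof of the Intractability Result}

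\begin{proof}[Proof of Theorem~\ref{thm:planted}(ii)]
Let $t=\lceil\log S\rceil+2j\lceil\log(n+1)\rceil$ and $\Lambda=(10t)^{d+4}$. By Lemma~\ref{lem:stable}, the circuit is $(\Lambda,j)$-stable. By \eqref{eq:couple}, its advantage is at most the probability that $O(H_K^+)\neq O(H^+_\varnothing)$.

Suppose that this event occurs, and choose a minimal $X\subseteq K$ with $O(H_X^+)=O(H_K^+)$. Then $X$ is nonempty, and it is active for $O$ in the planted cube by Lemma~\ref{lem:cross}(a). Either $|X|\le j$, or Lemma~\ref{lem:cross}(b) gives a $j$-crossing inside $K$. By Proposition~\ref{prop:planted}, the advantage is therefore at most
\[
2\Lambda N^{-(1-1/r)}+\frac{S\Lambda^{2j}}{\Phi_N(j)}.
\]
We have $N=n^{\gamma+o(1)}$, $j=O(k_0)$ and $t=O(\log^2n)$, so $\Lambda=n^{o(1)}$. The first term is $n^{-\gamma(1-1/r)+o(1)}$. By \eqref{eq:asym}, the second is at most $n^{-(\eta-o(1))k_0}$, which is smaller because $k_0\to\infty$.
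\end{proof}

\end{document}
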